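\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\fN}{\mathsf N}
\newcommand{\fS}{\mathsf S}
\newcommand{\fE}{\mathsf E}
\newcommand{\fW}{\mathsf W}
\newcommand{\enw}{\mathsf{nw}}
\newcommand{\ene}{\mathsf{ne}}
\newcommand{\esw}{\mathsf{sw}}
\newcommand{\ese}{\mathsf{se}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\var}{var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title{Glimm's Theorem for Rough Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
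\maketitle

\begin{abstract}
Glimm's existence theorem requires data of small total variation. We show that small $p$-variation is enough, for any $p<3$, if the system is strictly hyperbolic and has coordinates of Riemann invariants. This covers every strictly hyperbolic $2\times2$ system, with no convexity assumption. The exponent $3$ cannot be exceeded. The proof treats the interaction terms of the Glimm scheme as the coboundary of a two-parameter increment.
\end{abstract}

\tableofcontents

\section{Introduction}

For a strictly hyperbolic system in one space dimension,
\begin{equation}\label{eq:cl}
\partial_tu+\partial_xf(u)=0,\qquad u(0)=\bar u,\qquad u\in\R^n,
\end{equation}
Glimm's theorem \cite{Gl} provides a global solution when $\bar u$ has small total variation. His assumption that each field is genuinely nonlinear or linearly degenerate was removed in \cite{Liu,Bi2,BB}. The assumption on the total variation is harder to remove, because the proofs add up the absolute values of the waves created by interactions.

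For $n\ge3$, resonances can amplify small oscillations \cite{JMR,RY}. We therefore consider systems with \emph{Riemann coordinates}, that is, coordinates $w_1,\dots,w_n$ such that $r_i=\partial u/\partial w_i$ is an eigenvector of $Df$ for the $i$th eigenvalue $\lambda_i$. These are the rich systems of \cite{Se}. For $n=2$ such coordinates always exist locally.

\medskip
The natural scale beyond bounded variation is that of $p$-variation, which is propagated by scalar equations \cite{BGJ}. The problem is to find for which $p$ Glimm's theorem survives. The closest earlier result is due to Glass \cite{Gla}, who reaches $p\le3/2$ for $2\times2$ systems with $r_i\cdot\nabla\lambda_i\ge0$.

More is known under stronger assumptions on a $2\times2$ system. If both fields are genuinely nonlinear, small bounded data suffice \cite{GL,BCM}. If one is genuinely nonlinear and the other linearly degenerate, Haspot and Junca \cite{HJ} need finite $3$-variation of one Riemann invariant only. Compensated compactness handles bounded data for special systems with invariant regions \cite{DiP}. In the negative direction, Bourdarias, Choudhury, Guelmame and Junca \cite{BCGJ} found triangular systems whose solutions become unbounded when the $3$-variation is infinite. To our knowledge, the range $3/2<p<3$ was open in Glass's class, and the whole range $1<p<3$ was open for general $2\times2$ systems.

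\medskip
Here we settle both ranges. For $g:\R\to\R^n$, let $N_\eta(g)$ be the largest number of non-overlapping intervals $[x,y]$ with $|g(y)-g(x)|>\eta$. The \emph{weak $p$-variation} of $g$ is
\[
[g]_p=\sup_{\eta>0}\,\eta\,N_\eta(g)^{1/p}.
\]
We have $[g]_p\le\|g\|_{p\text{-var}}$, and $\|g\|_{q\text{-var}}\le C_{p,q}[g]_p$ for $q>p$. Let $f$ be smooth on a closed ball centred at $0$. An \emph{entropy solution} is a weak solution with values in this ball which satisfies the entropy inequality for every convex $C^2$ entropy.

\begin{theorem}\label{th:main}
Suppose that \eqref{eq:cl} is strictly hyperbolic and has Riemann coordinates near $0$. Let $1<p<3$. There are $\eps_*,C>0$ such that, whenever $\sup|\bar u|+[\bar u]_p\le\eps_*$, there is an entropy solution $u\in C([0,\infty);L^1_{\rm loc})$ with
\[
[u(t)]_p+\sup_x|u(t,x)-\bar u(-\infty)|\le C\,[\bar u]_p\qquad\text{for all }t\ge0.
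\]
For $p=3$ this statement is false, already for a $2\times2$ system.
\end{theorem}

The theorem applies in particular to data of small $p$-variation, such as a small multiple of a compactly supported $C^\alpha$ function with $\alpha>1/3$. Its negative part is a simple version of the phenomenon found in \cite{BCGJ}.

\medskip
The method has a parallel in the work of Chouk and Gubinelli on rough sheets \cite{CG}. They regard a two-parameter sum which does not converge absolutely as an element of a complex of increments. They then dissect it into one-dimensional boundary integrals and a remainder, and control the remainder through its coboundary, which consists of products of increments in the two directions.

In Riemann coordinates, the waves created in the Glimm scheme form exactly the coboundary $\delta\phi$ of an increment $\phi$ which is cubic in the wave strengths. For rough data, $\sum|\delta\phi|$ is not bounded uniformly in the mesh. We split $\phi$ into a part with small sums along characteristics and a part with summable coboundary, and estimate the latter by boundary terms and products of crossing waves. As in \cite{CG}, the threshold $1/3$ appears because cubic terms must be summed over all scales. We use the notation $\delta$, but no theorem, of \cite{CG}.

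Other ingredients are borrowed too. Wave fans are built by the fixed point of \cite{Bi1,BB}. The use of their area to measure interactions follows \cite{Liu,Bi2}, and Lemma~\ref{lem:compare} is related to the entropy rate criterion \cite{Da}. The description of $p$-variation by approximation with functions of bounded variation goes back to \cite{Y,BP}. The main new step is in Sec.~\ref{sec:analysis}. Without convexity a shock may split and recombine arbitrarily often, and we follow only those parts of it which are admissible with a margin.

We do not prove uniqueness; see \cite{BMV,CFK} for results in the genuinely nonlinear $2\times2$ case. The quantity we propagate is the weak $p$-variation. The case of small ordinary $3$-variation is not decided here.

\medskip
\noindent\textbf{Plan.}
Sec.~\ref{sec:one} studies the waves of a single family. Sec.~\ref{sec:complex} introduces the increments of the Glimm scheme and their approximations. Sec.~\ref{sec:analysis} contains the main estimate. Sec.~\ref{sec:construction} constructs the solution and treats $p=3$.

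\section{Waves of one family}\label{sec:one}

Constants $C$ depend only on $f$ and $p$. States are written in Riemann coordinates and lie in a small fixed neighbourhood of $w(0)=0$. All lengths $L,l$ are small. We write $\ee_i$ for the standard basis, and $(x)_\pm$ for positive and negative parts.

\subsection{Fans}

Fix a family $i$ and a sign $\iota=\pm1$. Consider curves $\tau\mapsto(w,v,s)$, with $v$ near $0$ and $s$ near $\lambda_i$, such that
\begin{equation}\label{eq:profile}
w_i'=\iota,\qquad \bigl(f(u)-\iota v\,r_i\bigr)'=s\,u',\qquad u=u(w).
\end{equation}
The second equation reads $\sum_j(\lambda_j-s)w_j'r_j=\iota v'r_i+\iota v\sum_jw_j'\,\partial_{w_j}r_i$. By strict hyperbolicity it is equivalent to
\begin{equation}\label{eq:ode}
w_j'=v\,a_j(w,v,s)\quad(j\ne i),\qquad v'=\lambda_i(w)-s+v\,b(w,v,s),
\end{equation}
with smooth functions $a_j,b$.

A \emph{fan} is a Lipschitz solution on $[0,L]$ such that $v(0)=v(L)=0$, $v\ge0$, $|v''|\le C_*$, and $s$ is nondecreasing and locally constant on $\{v>0\}$. The constant $C_*\ge1$ is fixed by the next proof. The \emph{strength}, \emph{transversal increment} and \emph{area} of a fan are
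\[
\sigma=\iota L,\qquad \phi=w(L)-w(0)-\sigma\ee_i,\qquad D=\int_0^Lv .
\]
Since $v\le CL^2$, we have $|\phi|+D\le C|\sigma|^3$. Cutting a fan at a zero of $v$ gives two fans.

\begin{lemma}\label{lem:riemann}
Two states $w^-,w^+$ are joined by successive fans of the families $1,\dots,n$. Their strengths depend continuously on $w^\pm$ and are at most $C|w^+-w^-|$ in modulus. These fans define a self-similar entropy solution, all of whose values are states of the fans at zeros of $v$.
\end{lemma}

\begin{proof}
A fan starting at $w^0$ is obtained by solving the first equation of \eqref{eq:ode} together with
\[
F(\tau)=\int_0^\tau(\lambda_i+vb),\qquad v=F-\conv F,\qquad s=(\conv F)' ,
\]
where $\conv$ is the convex envelope on $[0,L]$. Put $\tau=Ly$, $v=L^2V$, $s=\lambda_i(w^0)+LS$, and $w_j=w_j^0+L^3Z_j$ for $j\ne i$. Then $(F'-\lambda_i(w^0))/L$ is a smooth function of $(y,w^0,L,V,S,Z)$, and its derivatives in $(V,S,Z)$ are $O(L)$. The map $F'\mapsto(\conv F)'$ is $1$-Lipschitz for the supremum norm, and it does not increase Lipschitz constants.

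Hence updating first $(V,S)$ and then $Z$ is a contraction, for the supremum norm, on a large ball of Lipschitz functions. The fixed point is Lipschitz in $(w^0,L)$. So $\phi$ has Lipschitz constant $O(L^2)$ in $(w^0,\sigma)$, and a second contraction argument solves $w^+-w^-=\sum_j(\sigma_j\ee_j+\phi_j)$.

To the speed $\xi$ assign the state at the last $\tau$ with $s(\tau)\le\xi$, or at $\tau=0$ if there is none. There $v=0$. Thus \eqref{eq:profile} gives $df(u)=\xi\,du$, and $u(x/t)$ is a weak solution.

A discontinuity corresponds to an interval $[a,a']$ on which $s$ is constant. Solve \eqref{eq:ode} from $(w(a),0)$ with an arbitrary constant speed. The value of $v$ after a length $l$ is strictly decreasing in that speed, and by \eqref{eq:profile} it vanishes at the speed of the Hugoniot jump of strength $\iota l$. Since $v\ge0$ on $[a,a']$, all the intermediate Hugoniot speeds are at least $s$. This is Liu's condition.

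A weak solution of small total variation whose shocks satisfy Liu's condition is the limit of the solutions with vanishing identity viscosity \cite{BB,BDL}. It therefore satisfies every convex entropy inequality.
\end{proof}

\subsection{Jumps}

Solve the last equation of \eqref{eq:ode} for $s$ in terms of $(w,v,v')$, and also differentiate it. Since $s'\ge0$, a fan satisfies almost everywhere
\begin{equation}\label{eq:second}
w_j'=v\,A_j(w,v,v')\quad(j\ne i),\qquad v''\le B(w,v,v'),
\end{equation}
with smooth $A_j,B$. Equality holds on $\{v>0\}$.

Consider \eqref{eq:second} with equality on $[0,l]$, and prescribe $w(0)=z$, $v(0)=p_0$ and $v(l)=p_0+p_1l$. Rescale to $[0,1]$ and express $v,v'$ through $v''$ by the Dirichlet Green function. This gives a contraction, so there is a unique small solution, and the rescaled functions $w,v,v',v''$ are Lipschitz in $(z,l,p_0,p_1)$. Moreover
\begin{equation}\label{eq:Gamma}
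v(\tau)=p_0+p_1\tau+\tau(l-\tau)\,\Gamma(\tau/l),
\end{equation}
where $-2\Gamma$ is a weighted average of $v''$. So $\Gamma$ is also bounded and Lipschitz in the parameters.

For $p_0=p_1=0$ we call this solution the \emph{jump} $(z,l)$. It need not satisfy $v\ge0$. Let $\Phi(z,l)$ be its transversal increment, $\mathcal A(z,l)$ its area, and $\gamma(z,l)=\inf\Gamma$ its \emph{margin}. The preceding discussion shows that
\begin{equation}\label{eq:lip}
l^{-3}\Phi,\qquad l^{-3}\mathcal A,\qquad \gamma\qquad\text{are bounded and Lipschitz in }(z,l).
\end{equation}

\subsection{Dissection of a fan}

A \emph{skeleton} of a fan or jump on $[0,L]$ is a finite family of non-overlapping intervals $[a_k,a_k+l_k]\subset[0,L]$, called \emph{pieces}. It determines a continuous curve $(\hat w,\hat v)$ with $\hat w(0)=w(0)$. On each piece this curve is a jump, and elsewhere $\hat w'=\iota\ee_i$ and $\hat v=0$.

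The state $\hat w(a_k)$ is the \emph{base point} of the piece. The margin of the piece is that of its jump. We put $\hat D=\int\hat v$. Since $\sum l_k^3$ is small, \eqref{eq:lip} gives, for any states $z_k$,
\begin{equation}\label{eq:stable}
\max_k|z_k-\hat w(a_k)|\le2\max_k\Bigl|z_k-w(0)-\iota a_k\ee_i-\sum_{k'<k}\Phi(z_{k'},l_{k'})\Bigr| .
\end{equation}

\begin{lemma}\label{lem:compare}
For every skeleton of a fan,
\[
\Omega:=\sup|w-\hat w|\le C(D-\hat D).
\]
On a piece $[a,a']$ of margin $\gamma$ we have $v(\tau)\ge(\gamma-C\Omega)(\tau-a)(a'-\tau)$.
\end{lemma}

\begin{proof}
Let $y=v-\hat v$. Outside the pieces and at their endpoints, $y\ge0$. On a piece $J=[a,a']$ of length $l$, \eqref{eq:second} gives
\[
y''\le C\Omega+\beta_1y'+\beta_0y
\]
with bounded coefficients. The maximum principle on a short interval yields
\begin{equation}\label{eq:ylower}
y\ge-C\Omega(\tau-a)(a'-\tau).
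\end{equation}
This proves the second assertion.

Next let $g=C(\Omega+|y|+|y'|)\ge y''$, and solve $k''=-g$ on $J$ with zero boundary values. Then $|k'|\le\int_Jg$ and $0\le k\le l\int_Jg$. The function $y+k$ is concave and nonnegative, so its variation is at most $4l^{-1}\int_J(y+k)$. Hence
\[
\int_J|y'|\le\frac4l\int_J|y|+5l\int_Jg,
\qquad\text{and so}\qquad
\int_J|y'|\le\frac Cl\int_J|y|+Cl^2\Omega .
\]
We have $|w'-\hat w'|\le C|y|+Cl^2(\Omega+|y'|)$ on $J$, and $|w'-\hat w'|\le C|y|$ outside the pieces. Integration gives $\Omega\le C\int|y|+CL^3\Omega$. By \eqref{eq:ylower}, $\int|y|\le D-\hat D+CL^3\Omega$. The first assertion follows.
\end{proof}

\begin{lemma}\label{lem:dissect}
Let $\mu>0$. Every fan, and every jump of margin at least $-\mu$, has a skeleton whose pieces have margin at least $\mu$ and for which
\[
|D-\hat D|+|w(L)-\hat w(L)|\le C\mu L^3 .
\]
\end{lemma}

\begin{proof}
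Put $V=v-3\mu\tau(L-\tau)$. Then $-4\mu\tau(L-\tau)\le\conv V\le0$. Therefore $|(\conv V)'|\le4\mu L$, and $|v|\le\mu L^2$ wherever $V=\conv V$.

Let $J=(a,a')$ be a component of $\{V>\conv V\}$, of length $l$. On $J$ the function $v$ exceeds its chord by at least $3\mu(\tau-a)(a'-\tau)$. For a fan this implies $v>0$ on $J$. In both cases, then, equality holds in \eqref{eq:second} on $J$. The representation \eqref{eq:Gamma} applies there with
\[
|p_0|\le\mu L^2,\qquad |p_1|\le7\mu L,\qquad \Gamma\ge3\mu .
\]
Comparison with $p_0=p_1=0$ gives $\gamma(w(a),l)\ge2\mu$ and
\[
\Bigl|\int_Jv-\mathcal A(w(a),l)\Bigr|+\bigl|w(a')-w(a)-\iota l\ee_i-\Phi(w(a),l)\bigr|\le C\mu L^2l .
\]
Take as pieces finitely many components, so that the others have total length at most $\mu L$. The integral of $|v|$ outside the pieces is at most $C\mu L^3$. By \eqref{eq:stable}, the base points differ from the states $w(a)$ by at most $C\mu L^3$. Now apply \eqref{eq:lip}.
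\end{proof}

\section{The increment complex of the Glimm scheme}\label{sec:complex}

\subsection{Increments}

Fix $h>0$ and a number $\bar\lambda$ larger than the moduli of all wave speeds. The point $(mh,k\bar\lambda h)$, $m\ge0$, is a \emph{node} if $m+k$ is even and a \emph{face} otherwise. The node $P=(m,k)$ has neighbouring faces $\fW,\fE=(m,k\mp1)$ and $\fS,\fN=(m\mp1,k)$. It has incoming edges $\esw,\ese$ from the nodes $(m-1,k\mp1)$, and outgoing edges $\enw,\ene$ to the nodes $(m+1,k\mp1)$. The left and right faces of these edges are
\[
\esw:(\fW,\fS),\qquad \ese:(\fS,\fE),\qquad \enw:(\fW,\fN),\qquad \ene:(\fN,\fE).
\]
We also call $\fW,\fE$ the left and right faces of $P$.

The scheme assigns a state $w$ to each face, starting from a bottom row $\bar w$ which is constant near $\pm\infty$. At $P$ it solves the Riemann problem from $w(\fW)$ to $w(\fE)$, and takes for $w(\fN)$ the value at some speed $\xi_P\in(-\bar\lambda,\bar\lambda)$. Until Sec.~\ref{sec:construction} these speeds are arbitrary. We consider finitely many rows of nodes, together with the edges leaving them.

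The part of the Riemann solution to the left of the sample is carried by $\enw$, and the rest by $\ene$. Let $\theta_i(P)\in[0,1]$ be the fraction of the length of the $i$-fan carried by $\enw$. Choosing suitably for trivial fans, we have
\begin{equation}\label{eq:order}
i<j\quad\Longrightarrow\quad\theta_i=1\ \text{ or }\ \theta_j=0 .
\end{equation}
Each edge thus carries $n$ fans. Their strengths $\sigma_j$ and transversal increments $\phi_j=(\phi_j^1,\dots,\phi_j^n)$ are functions on edges.

For a function $g$ on faces, $\delta g$ is the function on edges given by the right value minus the left value. For a function $x$ on edges, put
\[
x(P)=x(\enw)+x(\ene),\qquad \delta x(P)=x(P)-x(\esw)-x(\ese).
\]
The incoming terms are omitted in the bottom row. In the other rows $\delta\delta=0$. Since $\delta w=\sum_j(\sigma_j\ee_j+\phi_j)$, in those rows we have, for a fixed family $i$,
\begin{equation}\label{eq:source}
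\delta\sigma_i=\rho^-+\rho^+,\qquad \rho^-=-\sum_{j<i}\delta\phi_j^i,\qquad \rho^+=-\sum_{j>i}\delta\phi_j^i .
\end{equation}

Suppose that $\delta g=\sum_jx_j$. On an edge or at a node, call $g(\text{left face})+\sum_{j<i}x_j$ the \emph{left value} of $g$. On passing from an incoming edge to $P$, it changes by
\begin{equation}\label{eq:left}
\sum_{j<i}\delta x_j(P)+
\begin{cases}
\ \ \sum_{j<i}x_j(\ese)&\text{from }\esw,\\[2pt]
-\sum_{j\ge i}x_j(\esw)&\text{from }\ese.
\end{cases}
\end{equation}

\subsection{Products of increments}

An edge leaving $P$ is \emph{open to $i$} if it is $\enw$ and $\theta_i>0$, or if it is $\ene$ and $\theta_i<1$. An \emph{$i$-path} is an upward path of such edges. An \emph{$i$-weight} is a nonnegative summable function $a$ supported on them. Its \emph{mass} is $\|a\|=\sum_P(\delta a(P))_+$.

Distributing the incoming weight row by row, we can write $a$ as a nonnegative combination of indicators of $i$-paths, with coefficients summing to $\|a\|$. In particular the sum of $a$ over a row is at most $\|a\|$.

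An $i$-path arriving along $\esw$ is said to \emph{cross} the fans $j<i$ of $\ese$. If it arrives along $\ese$, it crosses the fans $j>i$ of $\esw$. The next lemma is Glimm's estimate for approaching waves.

\begin{lemma}\label{lem:cross}
If $i<j$, $a$ is an $i$-weight and $b$ is a $j$-weight, then
\[
\sum_Pa(\ese)\,b(\esw)\le\|a\|\,\|b\| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:order}, once an $i$-path and a $j$-path have met, the second is never strictly to the left of the first. So each pair of paths contributes at most once.
\end{proof}

\subsection{Approximation of the wave strengths}

\begin{definition}
An \emph{$\eta$-approximation} of the family $i$ consists of a real function $d$ on the bottom faces with $|d|\le\eta$, and real functions $\zeta_j$, $j\ne i$, on edges. We require $|\zeta_j|\le b_j$ for some $j$-weights with $\sum_j\|b_j\|\le\eta$. Its \emph{budget} is
\[
K=\var(\bar w_i-d)+\sum_{j\ne i}\sum_P\bigl|\delta(\phi_j^i-\zeta_j)(P)\bigr| ,
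\]
where $\var$ denotes total variation.
\end{definition}

Write $\zeta^<=\sum_{j<i}\zeta_j$ and $\zeta^>=\sum_{j>i}\zeta_j$. Extend $d$ to all faces by
\begin{equation}\label{eq:d}
d(\fN)=(1-\theta_i)\bigl(d(\fW)+\zeta^<(\enw)\bigr)+\theta_i\bigl(d(\fE)-\zeta^>(\ene)\bigr).
\end{equation}
On edges and at nodes put
\[
d^-=d(\text{left face})+\zeta^<,\qquad d^+=d(\text{right face})-\zeta^>,\qquad \tilde\sigma_i=\sigma_i-(d^+-d^-).
\]
Then
\begin{equation}\label{eq:tilde}
\delta(w_i-d)=\tilde\sigma_i+\sum_{j\ne i}(\phi_j^i-\zeta_j).
\end{equation}

At a node above the bottom row, define the \emph{loss}
\[
\omega=\min\bigl(|\sigma_i(\esw)|,|\sigma_i(\ese)|\bigr)\,\mathbf 1_{\sigma_i(\esw)\sigma_i(\ese)<0}+|\rho^-|+|\rho^+| .
\]
A tilde on any such expression means that $\sigma_i,\phi_j^i$ are replaced by $\tilde\sigma_i,\phi_j^i-\zeta_j$.

\begin{lemma}\label{lem:approx}
An $\eta$-approximation with finite budget $K$ has the following properties.
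\begin{enumerate}
\item[(a)] $|d|\le2\eta$, $|d^\pm|\le3\eta$, $|\sigma_i-\tilde\sigma_i|\le6\eta$ and $|\omega-\tilde\omega|\le C\eta$.
\item[(b)] $\tilde\sigma_i(\enw)=\theta_i\tilde\sigma_i(P)$ and $\tilde\sigma_i(\ene)=(1-\theta_i)\tilde\sigma_i(P)$. Among the outgoing edges open to $i$, the leftmost has $d^-=d^-(P)$ and the rightmost has $d^+=d^+(P)$.
\item[(c)] $|\tilde\sigma_i|$ is an $i$-weight of mass at most $K$. Also $\sum_P|\delta\tilde\sigma_i|\le K$ and $\sum_P\tilde\omega\le2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Iterating \eqref{eq:d} expresses $d$ as an average over chains of faces which start in the bottom row. A step from $\fW$ to $\fN$ requires $\theta_i<1$ and contributes $\zeta^<(\enw)$. A step from $\fE$ to $\fN$ requires $\theta_i>0$ and contributes $-\zeta^>(\ene)$.

Let $j>i$. A $j$-path which uses the edge $\ene$ at a step of the second kind is then to the right of the chain. To return to the left it would have to use $\enw$ at a step of the first kind, which \eqref{eq:order} forbids. The case $j<i$ is symmetric. So each path in the decomposition of $b_j$ contributes at most once, and $|d|\le\eta+\sum\|b_j\|$. The other bounds follow.

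(b) By \eqref{eq:order}, $\zeta^<(\ene)=0$ if $\theta_i>0$, and $\zeta^>(\enw)=0$ if $\theta_i<1$. If $0<\theta_i<1$, then
\[
d^+(\enw)=d^-(\ene)=(1-\theta_i)d^-(P)+\theta_id^+(P),
\]
and the two outer values are $d^\mp(P)$. If $\theta_i\in\{0,1\}$, the open edge has $d^\pm=d^\pm(P)$ and the other edge has $d^+=d^-$.

(c) Applying $\delta$ to \eqref{eq:tilde} gives $\sum|\delta\tilde\sigma_i|\le K$. By (b), $\delta|\tilde\sigma_i|$ is at most $|\delta\tilde\sigma_i|$ minus twice the first term of $\tilde\omega$. The sum of $\delta|\tilde\sigma_i|$ over all nodes is nonnegative. This proves the remaining assertions.
\end{proof}

For every $\eta>0$ there is a function $d$ on the bottom row with
\begin{equation}\label{eq:bottom}
|d|\le\eta,\qquad \var(\bar w_i-d)\le C[\bar w]_p^p\,\eta^{1-p}.
\end{equation}
Indeed, move from left to right and keep $\bar w_i-d$ constant until $|d|$ would exceed $\eta$. Then reset $d$ to zero. The jumps of $\bar w_i-d$ are increments of $\bar w_i$ larger than $\eta$ on non-overlapping intervals. Their moduli sum to at most $\eta N_\eta(\bar w_i)+\int_\eta^\infty N_t(\bar w_i)\,dt$.

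We shall propagate the following property, with a small parameter $\eps$.

\begin{hypothesis}[$H_\eps$]
We have $[\bar w]_p\le\eps$. For each family and each $0<\eta\le\eps$, there is an $\eta$-approximation with budget at most $\eps^p\eta^{1-p}$.
\end{hypothesis}

\begin{lemma}\label{lem:conseq}
Under $(H_\eps)$, all strengths are at most $7\eps$ in modulus, and there are $i$-weights $\psi_i$ with
\[
|\sigma_i|^3\le\psi_i,\qquad \|\psi_i\|\le C\eps^3 .
\]
On every row of faces, $[w]_p\le C\eps$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:approx} with $\eta=\eps$. Let $\tilde\sigma_i^{(k)}$ correspond to $\eta_k=2^{-k}\eps$, and put
\[
\psi_i=C\sum_{k\ge0}\eta_k^2\,|\tilde\sigma_i^{(k)}| .
\]
On an edge with $\sigma_i\ne0$, choose $k$ with $12\eta_k\le|\sigma_i|<24\eta_k$. Then $|\tilde\sigma_i^{(k)}|\ge|\sigma_i|/2$, which gives the lower bound for $\psi_i$. Its mass is at most $C\eps^p\sum_k\eta_k^{3-p}\le C\eps^3$, because $p<3$.

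By \eqref{eq:tilde}, the variation of $w_i-d$ on a row is at most $K+C\eps^3+\eta\le C\eps^p\eta^{1-p}$. Since $|d|\le2\eta$, we get $N_{5\eta}(w_i)\le C(\eps/\eta)^p$ for $\eta\le\eps$. Taking $\eta=\eps$ also bounds the oscillation of $w_i$ by $C\eps$.
\end{proof}

\section{Analysis of the cubic increments}\label{sec:analysis}

\begin{proposition}\label{prop:main}
Assume $(H_\eps)$ with $\eps$ small. For every $0<\kappa\le1$ there are functions $\hat\phi_i$ on edges such that
\begin{equation}\label{eq:main}
|\phi_i-\hat\phi_i|\le C\kappa|\sigma_i|^3,\qquad \sum_P|\delta\hat\phi_i(P)|\le C\eps^3\kappa^{1-p}.
\end{equation}
\end{proposition}

The proof occupies this section. We choose a small constant $c_0$, then a large constant $C_1$, and finally take $\eps$ small.

\subsection{Transport of skeletons}

We equip every fan with a skeleton, row by row. Each piece $J$ is born with a margin at least $\kappa$. We record its base point $z^0$ and length $l^0$ at birth, and the values
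\[
\Phi^0=\Phi(z^0,l^0),\qquad \mathcal A^0=\mathcal A(z^0,l^0).
\]
Define $\hat\phi_i$ on an edge as the sum of $\Phi^0$ over the pieces of its $i$-fan.

Suppose that $J$ currently has base point $z$ and length $l$. Its \emph{erosion} is $E=l^0-l$, its \emph{drift} is $|z-z^0|$, and we put
\[
m(J)=\max\bigl(E/l^0,\ |z-z^0|\bigr).
\]
A piece reduced to length zero is assigned drift zero. By \eqref{eq:lip},
\begin{equation}\label{eq:record}
|\Phi(z,l)-\Phi^0|+|\mathcal A(z,l)-\mathcal A^0|\le Cm(J)(l^0)^3,\qquad \gamma(z,l)\ge\kappa-Cm(J).
\end{equation}

At each node $P$, and for each family $i$, we perform four operations. In the bottom row we start with the empty skeleton.

\paragraph{1. Merge.}
For a piece of sign $\iota$ arriving at $P$, set
\[
(\Delta^-,\Delta^+)=
\begin{cases}
(\rho^-,\ \rho^++\sigma_i(\ese))&\text{from }\esw,\\
(\rho^-+\sigma_i(\esw),\ \rho^+)&\text{from }\ese .
\end{cases}
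\]
By \eqref{eq:source}, $\sigma_i(P)$ is the strength of its incoming fan plus $\Delta^-+\Delta^+$. Translate the piece by $\iota\Delta^-$ and intersect it with $[0,\iota\sigma_i(P)]$. This interval is understood to be empty if $\iota\sigma_i(P)\le0$. List the pieces from $\esw$ before those from $\ese$. The nonempty ones are correctly ordered and do not overlap.

\paragraph{2. Repair.}
Examine the pieces from left to right, computing base points with the repairs already made. A piece \emph{expires} if $m(J)>c_0\kappa$. If its length is zero, remove it. Otherwise apply Lemma~\ref{lem:dissect} to its current jump with $\mu=Cm(J)\ge\kappa$, as \eqref{eq:record} permits, and replace it by the resulting newborn pieces.

A repair changes $\sum\Phi^0$ and $\sum\mathcal A^0$ by at most $Cm(J)(l^0)^3$. After all repairs, every piece has $l\ge l^0/2$ and margin at least $3\kappa/4$.

\paragraph{3. Renew.}
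Let $L$ be the length of the fan. If $D-\hat D>C_1\kappa L^3$, replace the whole skeleton by a newborn one, given by Lemma~\ref{lem:dissect} with $\mu=\kappa$. In either case we now have $D-\hat D\le C_1\kappa L^3$. By Lemma~\ref{lem:compare}, $\Omega\le C\kappa L^3$, and
\[
v(\tau)\ge\tfrac12\kappa(\tau-a)(a'-\tau)\qquad\text{on each piece }[a,a'].
\]
It follows that
\begin{equation}\label{eq:protect}
\text{no zero of $v$ in $(0,L)$ lies within distance $c_0\kappa l^0$ of a piece.}
\end{equation}
To see this, let $\xi$ be such a zero. Then $v'(\xi)=0$, so $v(\tau)\le C_*(\tau-\xi)^2$. The point $\xi$ is not inside the piece. If, say, $a'\le\xi\le a'+t$ with $t=c_0\kappa l^0$, evaluation at $a'-t$ gives $\kappa l^0t/8\le4C_*t^2$. This is false for $c_0<1/(32C_*)$.

\paragraph{4. Cut.}
By \eqref{eq:protect}, each piece passes entirely to one of $\enw,\ene$. The base points on $\ene$ are now computed from the true state at the cut. By \eqref{eq:stable} they move by at most $2\Omega$, so $m(J)\le2c_0\kappa$. Apply the renewal test once more, separately to each of the two outgoing fans.

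\medskip
On every edge we now have $D-\hat D\le C_1\kappa|\sigma_i|^3$. Lemma~\ref{lem:compare} and \eqref{eq:record} give the first estimate in \eqref{eq:main}.

The \emph{cost} of a repair or renewal is the modulus of the change it makes in $\sum\Phi^0$. Let $Z(P)$ be the total cost at $P$, for all families, and let $Z=\sum_PZ(P)$. This sum has finitely many nonzero terms. Merges and cuts do not alter recorded values, so
\[
|\delta\hat\phi_i(P)|\le Z(P).
\]
It remains to bound $Z$.

Consider a renewal, and let $X=D-\hat D>C_1\kappa L^3$ just before it. By Lemmas~\ref{lem:compare} and~\ref{lem:dissect} and by \eqref{eq:record}, it costs at most $CX$. It increases $\sum\mathcal A^0$ by at least $X-C\kappa L^3$, with $C$ independent of $C_1$. For large $C_1$ this is at least $X/2$.

The sum of all changes of $\sum\mathcal A^0$ is the total recorded area on the last row. This is at most $C\eps^3$ by Lemma~\ref{lem:conseq}. Consequently
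\begin{equation}\label{eq:Z}
Z\le C\eps^3+C\sum_{J\text{ expires}}m(J)(l^0)^3=C\eps^3+C(R_1+R_2).
\end{equation}
Here $m(J)$ is evaluated at expiry. The sum $R_1$ collects the pieces with $m(J)=E/l^0$, and $R_2$ the others.

\subsection{The boundary terms}

\begin{lemma}\label{lem:erosion}
$R_1\le C\eps^3\kappa^{1-p}$.
\end{lemma}

\begin{proof}
Fix a family $i$ and a scale $\ell=2^{2-k}\eps$, $k\ge0$. Consider the pieces counted in $R_1$ with $\ell<l^0\le2\ell$. Take the approximation given by $(H_\eps)$ with $\eta=c_0\kappa\ell/28$. At expiry these pieces have $28\eta\le E\le l^0$. We take $\iota=1$; the other case follows by changing signs.

\medskip\noindent\textbf{Step 1: Gaps.}
Carry along the original interval $[a,a']$ of a piece, using the same translations but without shortening it. If the current fan has strength $\sigma$, define the two \emph{gaps}
\[
g^-=a,\qquad g^+=\sigma-a'.
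\]
They are nonnegative at birth, and a merge adds $\Delta^\pm$ to $g^\pm$. A cut can only decrease a gap. By \eqref{eq:protect}, a gap which is changed by a cut is nonnegative afterwards. In particular a cut never changes a negative gap.

The erosion is at most $\max(g^-)_-+\max(g^+)_-$, with maxima over the life of the piece. So one gap, denoted by $g^\pm$, is at most $-E/2$ after some merge. Take the longest run of consecutive nodes on the path of the piece which ends with that merge, and on which this gap is negative after each merge. The gap is nonnegative before the run. Hence
\begin{equation}\label{eq:run}
\sum_{\rm run}\Delta^\pm\le-E/2 .
\end{equation}

\medskip\noindent\textbf{Step 2: Passage to the approximation.}
Apply \eqref{eq:left} to $d$, with $x_i=\sigma_i-\tilde\sigma_i$ and $x_j=\zeta_j$ for $j\ne i$. At a merge, the changes of $d^-$ and $d^+$ are respectively
\[
\tilde\Delta^--\Delta^-+\chi\qquad\text{and}\qquad\Delta^+-\tilde\Delta^++\chi .
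\]
Here $\chi=\zeta^<(\ese)$ if the piece comes from $\esw$, and $\chi=-\zeta^>(\esw)$ otherwise.

The piece follows an $i$-path, so Lemma~\ref{lem:cross} gives $\sum|\chi|\le\eta$. The cuts within the run do not change $g^\pm$. By Lemma~\ref{lem:approx}(b), they do not change $d^\pm$ either. The sum therefore telescopes, and
\[
\Bigl|\sum_{\rm run}(\Delta^\pm-\tilde\Delta^\pm)\Bigr|\le7\eta\le E/4 .
\]
With \eqref{eq:run}, this gives $\sum_{\rm run}(\tilde\Delta^\pm)_-\ge E/4$.

On each incoming edge used by the piece, $\tilde\sigma_i\ge l^0/2-6\eta\ge E/4$. The definition of the loss then implies $\min((\tilde\Delta^\pm)_-,E/4)\le\tilde\omega$. We conclude that
\begin{equation}\label{eq:charge}
E\le4\sum_{P\in\rm run}\min(\tilde\omega(P),\ell).
\end{equation}

\medskip\noindent\textbf{Step 3: Summation.}
Suppose that $P$ belongs to the run of a piece. Before the merge at $P$, that piece lies within distance $(\Delta^\pm)_-+2\ell$ of one end of its fan. If $\sigma$ is the strength of this fan, then $\min(\sigma,(\Delta^\pm)_-)\le\omega(P)$. The pieces under consideration do not overlap and have length at least $\ell/2$. So the number of runs containing $P$ is at most
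\[
C\bigl(1+\omega(P)/\ell\bigr)\le C\bigl(1+\tilde\omega(P)/\ell\bigr).
\]
Summing \eqref{eq:charge} and using Lemma~\ref{lem:approx}(c), we obtain
\[
\sum E\le C\sum_P\tilde\omega(P)\le C\eps^p(\kappa\ell)^{1-p}.
\]
The contribution of this scale to $R_1$ is at most $C\eps^p\kappa^{1-p}\ell^{3-p}$. Since $p<3$, we can sum over $\ell$.
\end{proof}

\subsection{The mixed terms}

\begin{lemma}\label{lem:drift}
$R_2\le C\eps^3(\eps\kappa^{1-p}+Z)$.
\end{lemma}

\begin{proof}
Put $\eta=\kappa\eps$. For each family $k$, choose the bottom values as in \eqref{eq:bottom}, and take
\begin{equation}\label{eq:newapprox}
\zeta_j=\phi_j^k-\hat\phi_j^k,\qquad j\ne k.
\end{equation}
We have already shown that $|\zeta_j|\le C\kappa\psi_j$. Since $C\kappa\eps^3\le\eta$, this is an $\eta$-approximation. Its budget is at most
\[
K=C\eps\kappa^{1-p}+Z .
\]
Let $\tilde w$ have the components $w_k-d$ of these $n$ approximations. By \eqref{eq:tilde},
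\[
\delta\tilde w=\sum_jx_j,\qquad x_j=\tilde\sigma_j\ee_j+\hat\phi_j .
\]
Both $|x_j|$ and $|\phi_j|$ are bounded by the $j$-weight $b_j=|\tilde\sigma_j|+C\psi_j$, whose mass is at most $CK$.

Follow a piece $J$ of the family $i$, and put
\[
y=\tilde w(\text{left face})+\sum_{j<i}x_j+\sum_{J'\text{ before }J}\Phi^0(J'),
\]
where $J'$ runs over pieces of the same fan. At the birth of $J$ and at its expiry, all the preceding pieces have $m(J')\le2c_0\kappa$. At both moments, therefore, $y$ agrees with the base point of $J$ up to $C\eta$ in every component other than the $i$th.

We now follow these components of $y$.
\begin{itemize}
\item A merge changes them according to \eqref{eq:left}. If $J$ comes from $\ese$, the term $-\hat\phi_i(\esw)$ is cancelled by the pieces newly listed before $J$. What remains is $\sum_{j<i}\delta x_j$ and the terms $\pm x_j$ of the crossed fans.
\item Repairs and renewals of other pieces change them by at most their cost.
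\item Passage to an outgoing edge does not change them, by \eqref{eq:order} and $\delta\tilde w=\sum x_j$.
\end{itemize}

For the $i$th component of the base point, apply \eqref{eq:left} to $w_i$. The translation in the merge cancels all terms except the $\pm\phi_j^i$ of the crossed fans. Shortening moves this component by at most $E$ in total, and cuts do not move it. Altogether,
\[
|z-z^0|\le C(\eta+E)+C\sum_{P\text{ visited}}\Bigl(Y(P)+\sum_{\text{fans crossed at }P}b_j\Bigr),
\qquad Y(P)=Z(P)+\sum_j|\delta\tilde\sigma_j(P)| .
\]
For a piece counted in $R_2$ we have $|z-z^0|=m(J)>c_0\kappa$ and $E\le7\eps\,m(J)$. So the term $C(\eta+E)$ can be absorbed on the left.

Multiply by $(l^0)^3$ and sum over these pieces. On any edge, $\sum(l^0)^3\le8\psi_i$. Each visit to a node uses at least one of its four edges. Lemma~\ref{lem:cross} and the bound $\sum_PY\le CK$ give
\[
R_2\le C\eps^3\sum_PY(P)+C\sum_{i\ne j}\|\psi_i\|\,\|b_j\|\le C\eps^3K .\qedhere
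\]
\end{proof}

Inserting the two lemmas in \eqref{eq:Z} gives $Z\le C\eps^3\kappa^{1-p}+C\eps^3Z$. Since $Z$ is finite and $\eps$ is small, Proposition~\ref{prop:main} follows. \qed

\begin{proposition}\label{prop:improve}
Assume $(H_\eps)$ with $\eps$ small. For each family and each $0<\eta\le\eps$, there is an $\eta$-approximation with budget at most
\[
C\bigl([\bar w]_p^p+\eps^{p+2}\bigr)\eta^{1-p}.
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:newapprox} with $\kappa=\eta/\eps$, and apply \eqref{eq:bottom} and \eqref{eq:main}.
\end{proof}

\section{Construction of the solution and the critical exponent}\label{sec:construction}

\subsection{Proof of Theorem~\ref{th:main}}

We may assume $[\bar u]_p>0$. The function $\bar u$ has one-sided limits everywhere, including at $\pm\infty$. Let $\bar w$ be its values at the bottom faces in $[-1/h,1/h]$, extended by the limits at $\pm\infty$. Then $[\bar w]_p\le C[\bar u]_p$, and the corresponding step functions converge to $\bar u$ almost everywhere.

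\paragraph{Step 1: Uniform bounds.}
Put $\eps=C_0[\bar u]_p$. Choose first $C_0$ large and then $\eps_*$ small. By Proposition~\ref{prop:improve}, on any number of rows,
\begin{equation}\label{eq:boot}
(H_{2\eps})\quad\Longrightarrow\quad(H_\eps).
\end{equation}

On the bottom row, $\sum|\phi_j|\le C\|\bar w\|_{3\text{-var}}^3\le C\eps^3$. So \eqref{eq:bottom} with $\zeta_j=0$ gives $(H_{2\eps})$ there.

Suppose that $(H_\eps)$ holds up to some row. The state near $-\infty$ does not change. By Lemma~\ref{lem:conseq}, all states stay in the neighbourhood where Lemma~\ref{lem:riemann} applies, so the next row is defined. Its strengths are bounded by $C$ times the sum of the moduli of the incoming strengths. Thus $\sum|\delta\phi_j|\le C\eps^3$ on the new row.

Extend each $\zeta_j$ and $b_j$ to the new edges by dividing the incoming sum in the proportions $\theta_j$ and $1-\theta_j$. The masses are unchanged, and the budgets increase by at most $C\eps^3$. This gives $(H_{2\eps})$, where for $\eps<\eta\le2\eps$ we use the $\eps$-approximation.

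By \eqref{eq:boot} and induction, the scheme is defined for all time and for every choice of the speeds $\xi_P$. On each row,
\begin{equation}\label{eq:uniform}
[w]_p\le C\eps,\qquad \sum_{P\text{ in the row}}|\sigma(P)|^3\le C\eps^3,\qquad \sigma=(\sigma_1,\dots,\sigma_n).
\end{equation}

\paragraph{Step 2: Convergence.}
Choose the $\xi_P$ independently and uniformly in $(-\bar\lambda,\bar\lambda)$. Let $u^h$ consist of the Riemann solutions in each strip $mh\le t<(m+1)h$. Fix $\varphi\in C_c^1$, and let $\mathcal E$ be a convex entropy or a component of $u$. The error in the corresponding weak formulation is a sum over cells of terms
\[
\int_{\rm cell}\varphi(mh,x)\bigl[\mathcal E(u^h(mh+,x))-\mathcal E(u^h(mh-,x))\bigr]\,dx .
\]
There are $O(h^{-1})$ relevant rows, each with $O(h^{-1})$ relevant cells.

Replace $\varphi$ by its value at the centre of each cell. By \eqref{eq:uniform} and H\"older's inequality, this changes the sum by
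\[
O\Bigl(h^2\sum_P|\sigma(P)|\Bigr)=O(h^{1/3}).
\]
The remaining terms are martingale differences. Their total variance is
\[
O\Bigl(h^2\,\mathbb E\sum_P|\sigma(P)|^2\Bigr)=O(h^{2/3}).
\]
Along $h=2^{-k}$, Doob's inequality and the Borel--Cantelli lemma show that the errors tend to zero almost surely, uniformly in the final time. Fix a realization for which this holds for countable dense sets of test functions and of convex entropy pairs.

The step functions $u^h(mh+)$ have uniformly bounded $3$-variation. Each is therefore a uniformly H\"older function composed with a bounded monotone function. By Helly's theorem they are precompact for pointwise convergence, and hence in $L^1_{\rm loc}$. Within a strip, \eqref{eq:uniform} gives $\|u^h(t)-u^h(mh+)\|_{L^3}^3\le Ch$.

The weak formulation shows that $t\mapsto\int u^h(t)\varphi\,dx$ is uniformly Lipschitz, up to errors which tend to zero. So a subsequence converges in $L^1_{\rm loc}$ for every $t$. The limit $u$ is an entropy solution with datum $\bar u$. It is weakly continuous and takes values in a compact subset of $L^1_{\rm loc}$, so it is strongly continuous.

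Finally, $[\,\cdot\,]_p$ is lower semicontinuous under pointwise convergence and bounds the oscillation. The estimates of the theorem follow from \eqref{eq:uniform}. \qed

\subsection{The case $p=3$}

Consider the system
\[
\partial_tu_1+\partial_x(u_1^2/2)=0,\qquad \partial_tu_2+\partial_x(u_2+u_1^2/2)=0 .
\]
Its eigenvalues are $u_1$ and $1$, so it is strictly hyperbolic near $0$. For $k\ge1$ and small $\eps>0$, let
\[
x_k=2^{-k},\qquad l_k=x_k/4,\qquad a_k=\eps k^{-1/3}.
\]
Let $\bar u_1$ rise linearly from $0$ to $a_k$ on $(x_k-l_k,x_k)$, and from $-a_k$ to $0$ on $(x_k,x_k+l_k)$. Let it vanish elsewhere, and take $\bar u_2=0$.

Removing the teeth with $a_k\le\eta/4$ changes $\bar u_1$ by at most $\eta/4$. It leaves a function of total variation at most $C\eps^3/\eta^2$. Hence $N_\eta(\bar u)\le C(\eps/\eta)^3$, that is, $[\bar u]_3\le C\eps$.

In any entropy solution, $u_1$ is the entropy solution of Burgers' equation. Each tooth keeps its support, and has a stationary shock with states $\pm a_k(t)$, where
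\[
a_k(t)=\frac{a_k}{1+a_kt/l_k}.
\]
Put $G(y)=-y-\log(1-y)$. The equations give
\[
(\partial_t+\partial_x)\bigl(u_2+G(u_1)\bigr)=-\sum_k\bigl(G(a_k(t))-G(-a_k(t))\bigr)\,\delta_{x=x_k},
\]
and this linear transport equation determines $u_2$. We have $G(a)-G(-a)\ge2a^3/3$, and $a_k(t)\ge a_k/2$ for $t\le x_k$. Integration along the line $x-t=y>0$ therefore gives
\[
u_2(t,t+y)\le C\eps-\frac{\eps^3}{12}\sum_{y<x_k<t+y}\frac1k .
\]
For each $t>0$ the right-hand side tends to $-\infty$ as $y\downarrow0$. So there is no bounded entropy solution on any time interval, however small $\eps$ is. This completes the proof of Theorem~\ref{th:main}. The same data have arbitrarily small $q$-variation for every $q>3$.

\end{document}
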